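\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\leT}{\leq_{\rm T}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\D}{\mathcal D}
\newcommand{\fin}{\mathrm f}

\begin{document}

\title{Lattice embeddings into the d.c.e.\ degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{d.c.e.\ degrees, Ershov hierarchy, lattice embeddings, infima}
\subjclass[2020]{Primary 03D28; Secondary 03D25, 03D55}

\begin{abstract}
We show that every finite lattice, and indeed every computable lattice,
embeds into the d.c.e.\ Turing degrees. A single embedding works for the
$n$-c.e.\ degrees for all $n$ with $2\leq n\leq\omega$, so these structures
have the same decidable existential theory in the language of lattices. We
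also show that the meets cannot always be made infima in the full structure
of the Turing degrees: the subspace lattice of $\mathbb F_2^{12}$ has no
embedding into the Turing degrees that takes only d.c.e.\ values.
\end{abstract}

\maketitle

\section{Introduction}

One of the first things to ask about a degree structure is which finite
lattices it contains. Sometimes the answer is all of them. This is so for the
Turing degrees below~$\mathbf0'$ (see Lerman~\cite{Lerman}) and for the
computably enumerable (c.e.)\ truth-table degrees (Fejer and
Shore~\cite{FS}; Haught~\cite{Haught}). The c.e.\ Turing degrees behave
differently. Lachlan~\cite{Lachlan} embedded the two five-element
nondistributive lattices $M_3$ and~$N_5$, but an obstruction appears at the
lattice~$S_8$, obtained by identifying the top of~$M_3$ with the bottom of the
four-element Boolean algebra.

\begin{thm}[Lachlan and Soare~\cite{LS}]\label{thm:LS}
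For every set~$Y$, the lattice~$S_8$ does not embed into the Turing degrees
that are c.e.\ in and above~$Y$.
\end{thm}

\noindent The theorem is stated in~\cite{LS} for $Y=\emptyset$, and its proof
relativizes. Lempp and Lerman~\cite{LL} later found an obstruction of another
kind; see~\cite{LLS} for a survey.

Between the c.e.\ sets and the $\Delta^0_2$ sets lies the Ershov hierarchy. Its
second level consists of the differences of c.e.\ sets, or \emph{d.c.e.}\
sets. Already here there are embeddings that have no c.e.\ counterpart.

\begin{thm}[Downey~\cite{Downey}; Lempp, Liu, Liu, Ng, Peng and
Wu~\cite{LLLNPW}]\
\begin{itemize}
\item The four-element Boolean algebra embeds into the d.c.e.\ degrees with
  $0$ and~$1$ preserved.
\item Every finite distributive lattice is isomorphic to a final segment of
  the d.c.e.\ degrees.
\end{itemize}
\end{thm}

\noindent The first of these results, from 1989, led to the following
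question, which is usually attributed to Downey.

\begin{qu}\label{qu:main}
Does every finite lattice embed into the d.c.e.\ degrees, or into the
$n$-c.e.\ degrees for a given $n\geq2$?
\end{qu}

\noindent We answer this positively. To our knowledge, embeddings were
previously available only for particular lattices and classes of lattices.

Theorem~\ref{thm:embed} embeds any computable lattice by d.c.e.\ sets, in such
a way that the meets are infima among all $\omega$-c.e.\ degrees. It therefore
settles Question~\ref{qu:main} for all $n\geq2$ at once, and it decides the
existential theories of these structures (Corollary~\ref{cor:exists}). The
place where infima are taken matters: Kaddah~\cite{Kaddah} showed that an
infimum in the $n$-c.e.\ degrees need not be one in the $(n+1)$-c.e.\ degrees.
So one could also read Question~\ref{qu:main} as asking for d.c.e.\ degrees
whose meets are infima among \emph{all} Turing degrees.
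Theorem~\ref{thm:no} shows that the answer is then negative. The question is
often posed with the further demand that $0$ and~$1$ be preserved. Our
embedding does not meet that demand, and we leave that version open
(Question~\ref{qu:ends}).

The idea behind the embedding has a parallel in the work of Cai, Downey, Epstein,
Lempp and Miller on sets of random strings~\cite[Section~4]{CDELM}, which
builds on games of Muchnik~\cite{MP}. They too must make the common value of
several reductions computable. They keep more room for themselves than their
opponent has, and they follow a strategy that succeeds unless he
\emph{cheats}. If he does, they reset the game, recover the old common value
from a board on which they have not moved, and charge the wasted room to his
limited resources. We use a similar treatment of cheating at the one step of
Lachlan's construction that fails for general lattices. The opponent's
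resource is now the number of times that his set may change, and a reset is
carried out by extracting numbers from our sets. An explicit strategy takes
the place of their appeal to determinacy.

Several other ingredients are classical. Traces come from
Lachlan~\cite{Lachlan}, and gates from Lerman's pinball
machine~\cite{Pinball}. Extracting numbers to restore a computation is the
standard d.c.e.\ technique, as in~\cite{Downey}, and Kaddah~\cite{Kaddah}
already made use of the fact that a common lower bound can change only
boundedly often.

\subsection{Definitions and background}

We follow the notation of Soare~\cite{Soare}, and we append~$[t]$ to an
expression to denote its value at the beginning of stage~$t$. A set~$X$ is
\emph{$n$-c.e.}\ if it has a computable approximation, starting from the empty
set, in which each $X(x)[t]$ changes at most~$n$ times. Thus d.c.e.\ means
$2$-c.e.: a number may enter and then leave, but it never comes back. The set
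is \emph{$\omega$-c.e.}\ if the number of changes is bounded by a computable
function of~$x$. For $2\leq n\leq\omega$, let~$\D_n$ be the upper semilattice
of Turing degrees of $n$-c.e.\ sets.

An \emph{embedding} of a lattice into an upper semilattice~$\D$ is an order
embedding that takes joins to joins and meets to infima in~$\D$. A lattice is
\emph{computable} if its universe and operations are computable.

Let $Z_t(x)\in\{0,1\}$ and $g(y)$ be primitive recursive functions. We call
the pair $(Z,g)$ \emph{honest} if~$g$ is nondecreasing and unbounded and, for
each~$y$, there are at most~$y$ stages~$t$ with
$Z_t\res g(y)\neq Z_{t+1}\res g(y)$. Every $\omega$-c.e.\ set is $\lim_tZ_t$
for some honest pair. To see this, slow the approximation down until it is
primitive recursive. Then let $g(y)$ be the greatest $k\leq y$ such that the
bounds for $0,\dots,k-1$ are each computed within~$y$ steps and have sum at
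most~$y$.

\section{Every computable lattice embeds into the d.c.e.\ degrees}
\label{sec:embed}

\begin{thm}\label{thm:embed}
Let~$L$ be a computable lattice. There are d.c.e.\ sets $A_a$, for $a\in L$,
such that for all $a,b\in L$,
\begin{enumerate}
\item $A_a\leT A_b$ if and only if $a\leq b$;
\item $A_{a\vee b}\equiv_{\rm T}A_a\oplus A_b$; and
\item every $\omega$-c.e.\ set computable from both $A_a$ and~$A_b$ is
  computable from~$A_{a\wedge b}$.
\end{enumerate}
In particular, $L$ embeds into~$\D_n$ whenever $2\leq n\leq\omega$.
\end{thm}

After adjoining a new least element, we may assume that~$L$ has at least two
elements and a least element~$0$, whose code is~$0$. Let~$L_x$ be the set of
elements with code at most~$x$.

A \emph{slot} is a pair $(x,c)$ with $c\in L_x$; we call~$x$ its \emph{block}
and~$c$ its \emph{color}. The slot has a supply of \emph{balls}
$\langle x,c,i\rangle$, for $i<M(x)$, where
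\[
M(x)=(x+1)^{3x+1}.
\]
We build a d.c.e.\ set~$B$ of balls and a c.e.\ set~$C$ of stages, and we put
\[
A_a=C\oplus\{\langle x,c,i\rangle\in B\mid c\leq a\}.
\]
A slot is \emph{occupied} if one of its balls is in~$B$. We regard the
number~$x$ of the $C$-component as lying in block~$x$, and we write
$A_a\res x$ for the restriction of~$A_a$ to the blocks below~$x$. By
convention, a computation at stage~$t$ depends only on blocks below~$t$.

Clearly $a\leq b$ implies $A_a\leT A_b$. The set
$O_c=\{y\mid(y,c)\text{ is occupied}\}$ is computable from~$A_c$. For each
functional~$\Phi$ and each $c\nleq d$ we have a requirement
\[
\mathcal P:\quad\Phi^{A_d}\neq O_c.
\]
For all functionals $\Phi,\Psi$, all $a,b\in L$ and all primitive recursive
pairs $(Z,g)$ we have a requirement
\[
\mathcal N:\quad(Z,g)\text{ is honest and }
\Phi^{A_a}=\Psi^{A_b}=\lim_tZ_t\implies\lim_tZ_t\leT A_{a\wedge b}.
\]
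Fix effective lists $\{\mathcal P_i\}_{i\in\omega}$ and
$\{\mathcal N_i\}_{i\in\omega}$ of these requirements.

Joins will be handled by a global rule.
\begin{quote}
$(*)$ If a ball of color $c\leq a\vee b$ enters block~$y$ at stage~$t$, then
for every~$x$ with $y<x\leq t$ and $a,b\in L_x$, one of the slots $(x,a)$ and
$(x,b)$ is occupied in $B[t+1]$.
\end{quote}
So a ball must be accompanied by traces in later blocks. For a slot $(y,c)$,
numbers $y\leq u\leq t$, and $e\in L$ with $c\nleq e$, define the \emph{task}
\[
T(y,c;u,t;e)=\{(y,c)\}\cup\{(x,c')\mid u<x\leq t,\ c'\in L_x,\ c'\nleq e\}.
\]
We call $(y,c)$ its \emph{leading slot} and~$t$ its \emph{date}. Filling these
slots does not change~$A_e$. On the other hand, if $c'\nleq e$ and
$c'\leq a\vee b$, then $a\nleq e$ or $b\nleq e$. Hence the task contains all
the traces that its slots need in the blocks above~$u$.

\subsection{A single requirement $\mathcal N$}

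Suppose that~$\mathcal P$ sees $\Phi^{A_d}(y_0)=0$ at stage~$u$. It would like
to fill the slots of $T(y_0,c_0;y_0,u;d)$, where~$c_0$ is its color. Doing so
all at once could destroy the computations on both sides of~$\mathcal N$. So we
fill the slots one at a time, starting with the highest block, and we wait
for~$\mathcal N$ to recover after each one.

When the turn of $(y,c)$ comes, at stage~$t$ say, its traces up to block~$u$
are in place, and it needs new ones only in the blocks in $(u,t]$. These blocks
are beyond the use of $\Phi^{A_d}(y_0)$, so the new traces need not
avoid~$A_d$. If $c\nleq a$, we use $T(y,c;u,t;a)$, and $\Phi^{A_a}$ holds the
common value in place. If $c\nleq b$, we can use the other side in the same
way.

The remaining case is $c\leq a\wedge b$. Now both sides change. The set
$A_{a\wedge b}$ changes too, in block~$y$, and this permits us to revise our
values for~$Z$ from $g(y)$ on. We have no control over $Z\res g(y)$, however.
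We make the move anyway, and we say that the opponent \emph{cheats} if he
answers by changing $Z\res g(y)$. In that event we \emph{reset}: we extract
every ball enumerated since the move, which brings back the old computations,
and we try again with fresh balls. He can afford to cheat only~$y$ times, and
we have more balls than that.

A reset damages whatever other strategies have recorded since the move. We
therefore enumerate the stage of the move into~$C$. This is too large to affect
the restored computations, and it tells every oracle to disregard the
intervening stages. Along the stages that remain, no ball is ever extracted and
the opponent never cheats.

\subsection{Tree of strategies}

A node of length~$2i$ works for~$\mathcal N_i$ and is called a \emph{gate}. It
has outcomes $\infty<\fin$, ordered from left to right. A node of length
$2i+1$ works for~$\mathcal P_i$, is called a \emph{$\mathcal P$-node}, and has
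a single outcome. We write~$\alpha^+$ for the leftmost child of~$\alpha$. The
\emph{gates of~$\alpha$} are the gates~$\beta$ with
$\beta\cat\infty\subseteq\alpha$.

For a gate~$\beta$, let $\ell(\beta,t)$ be the greatest $\ell\leq t$ such that
\[
\Phi^{A_a}(x)[t]=\Psi^{A_b}(x)[t]=Z_t(x)\quad\text{for all }x<\ell.
\]
A \emph{$\beta$-stage} is a stage at which~$\beta$ is visited and
$\ell(\beta,t)$ is greater than it was at all earlier visits. For a
$\mathcal P$-node~$\sigma$, every stage at which~$\sigma$ is visited is a
\emph{$\sigma$-stage}.

A node \emph{issues} a task by handing it to the longest of its gates. If the
node has no gates, then the task is instead \emph{executed} immediately: for
each of its slots, we enumerate into~$B$ a ball that has never been used. A
gate that holds a task works on it by opening \emph{trials}, each of which
issues a \emph{child} of that task. By the descendants of a task we mean the
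task itself, its children, their children, and so on.

To \emph{initialize} a node is to discard its witness, task and trial, and to
declare that it has not acted.

\subsection{Construction}

Start with $B=C=\emptyset$. At stage~$t$ we visit nodes, beginning at the root,
until some node ends the stage or we arrive at length~$t$. On
visiting~$\alpha$ we initialize all nodes to its right. If~$t$ is an
$\alpha$-stage, we also initialize all nodes to the right of~$\alpha^+$.

\medskip
\emph{Case $1$. $\alpha$ is a $\mathcal P$-node, with parameters $\Phi,c,d$.}

If~$\alpha$ has no witness, it picks a witness~$y$ greater than~$t$,
than~$|\alpha|$, than the code of~$c$, and than every witness picked so far by
any node.

If~$\alpha$ has a witness $y<t$, has not acted, and $\Phi^{A_d}(y)[t]=0$, then
it \emph{acts}: it initializes all its proper extensions, issues
$T(y,c;y,t;d)$, and ends the stage. Otherwise, we visit~$\alpha^+$.

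\medskip
\emph{Case $2$. $\alpha$ is a gate, with parameters $\Phi,\Psi,a,b,Z,g$.}

If~$t$ is not an $\alpha$-stage, visit $\alpha\cat\fin$. Otherwise, go through
the following steps.

\smallskip
\emph{Step $1$.} If~$\alpha$ has an open trial, say for the slot $(y,c)$ and
opened at stage~$r$, then close it. Suppose that
$Z_t\res g(y)\neq Z_r\res g(y)$, and that fewer than~$y$ trials for this slot
of the present task have been reset. Then \emph{reset}, with
\emph{target}~$r$: extract from~$B$ all balls that entered at stages $\geq r$,
enumerate~$r$ into~$C$, and end the stage. If the trial is closed without a
reset, declare the slot $(y,c)$ of the task to be \emph{finished}.

\smallskip
\emph{Step $2$.} If~$\alpha$ holds a task with an unfinished slot, let~$u$ be
the date of the task, and choose an unfinished slot $(y,c)$ with~$y$ as large
as possible. Put
\[
e=\begin{cases}
a&\text{if }c\nleq a,\\
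b&\text{if }c\leq a\text{ and }c\nleq b,\\
0&\text{if }c\leq a\wedge b.
\end{cases}
\]
No slot of a task has color~$0$, so $c\nleq e$. Open a trial for $(y,c)$, issue
$T(y,c;u,t;e)$, and end the stage.

\smallskip
\emph{Step $3$.} Discard the task, if there is one, and visit
$\alpha\cat\infty$.

\medskip
This completes the construction. Notice that when a node is visited, none of
its gates holds a task. In particular, a gate never holds two tasks. At each
stage we issue at most one task or perform at most one reset, and never both.
Whenever a node is initialized, so are its extensions. Finally, the slots of
any descendant of a task lie in blocks no lower than the leading slot of that
task, and no ball enters block~$x$ before stage~$x$.

\subsection{Verification}

\begin{lem}\label{lem:room}
We never run out of balls. Hence each~$A_a$ is d.c.e.
\end{lem}

\begin{proof}
Fix~$x$, and call a task \emph{relevant} if its leading slot lies in a block
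$\leq x$. Only relevant tasks have slots in block~$x$, and the parent of a
relevant task is relevant. A relevant task has at most $(x+1)^2$ slots in
blocks $\leq x$, and each of them gets at most $x+1$ trials. So it has at most
$(x+1)^3$ relevant children.

Since witnesses are distinct, $\mathcal P$-nodes issue at most $x+1$ relevant
tasks. Each comes from a node of length less than~$x$, and thus has fewer
than~$x$ gates to pass. It follows that at most $(x+1)(x+1)^{3x}=M(x)$
relevant tasks are executed. Each uses at most one ball from any slot, and no
ball is enumerated twice.
\end{proof}

\begin{lem}\label{lem:wait}
Let $t<t'$ be consecutive $\alpha$-stages, and suppose that~$\alpha$ is not
initialized between them. Then every reset at a stage in $(t,t')$ has target
greater than~$t$. Moreover, every task issued in $(t,t')$ either descends from
a task issued at stage~$t$ or has all its slots in blocks greater than~$t$.
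\end{lem}

\begin{proof}
During $(t,t')$, no node extending~$\alpha^+$ is visited. Since~$\alpha$ is not
initialized, no node to its left is visited, no $\mathcal P$-node
$\sigma\subsetneq\alpha$ acts, and there is no $\beta$-stage for a gate~$\beta$
with $\beta\cat\fin\subseteq\alpha$. So the only nodes that can issue tasks or
reset are the gates of~$\alpha$ and the nodes to the right of~$\alpha^+$.

When~$\alpha$ was visited at stage~$t$, the former held no tasks and the latter
were initialized. Hence all trials that they close in $(t,t')$ were opened
after~$t$, and all witnesses that they use are greater than~$t$.
\end{proof}

Suppose that a gate resets at stage~$t$ with target~$r$. By
Lemma~\ref{lem:wait}, no reset in $[r,t)$ has target $\leq r$. Therefore
\begin{equation}\label{eq:reset}
B[t+1]=B[r]\qquad\text{and}\qquad r\notin C[t].
\end{equation}
Call a stage~$t$ \emph{sound} if no reset at a stage $\geq t$ has target less
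than~$t$. By~\eqref{eq:reset}, $t$ is sound if and only if
$C[t]\res t=C\res t$, so~$C$ decides soundness. If~$t$ is sound, then
$B[t]\subseteq B$. A ball that enters at stage~$s$ belongs to the final
set~$B$ if and only if $s+1$ is sound.

\begin{lem}\label{lem:task}
Let~$T$ be a task issued at stage~$u$.
\begin{enumerate}
\item[(a)] Suppose that the gate~$\beta$ holds~$T$ at the beginning of a
  $\beta$-stage $t>u$, and does not reset at stage~$t$. Then
  $B[u]\subseteq B[t]$, and the balls of $B[t]\setminus B[u]$ in blocks
  $\leq u$ occupy exactly those slots of~$T$ that are finished after Step~$1$
  of stage~$t$.
\item[(b)] Suppose that~$\alpha$ issued~$T$, that~$t$ is the next
  $\alpha$-stage, and that~$\alpha$ is not initialized in between. Then
  $B[u]\subseteq B[t]$, and the balls of $B[t]\setminus B[u]$ in blocks
  $\leq u$ occupy exactly the slots of~$T$.
\end{enumerate}
\end{lem}

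\begin{proof}
We use induction on the number of gates of the node concerned. If~$\alpha$ has
none, then~$T$ is executed at stage~$u$, and~(b) follows from
Lemma~\ref{lem:wait}.

Next, assume~(b) for the tasks issued by~$\beta$; we prove~(a) for~$\beta$.
Stage~$u$ is a $\beta$-stage, and by Lemma~\ref{lem:wait}, nothing changes in
blocks $\leq u$ before the following $\beta$-stage. Suppose that~$\beta$ opens
a trial for a slot $(y,c)$ of~$T$ at stage~$s$, and closes it at stage~$s'$.
The only slot of the child task in a block $\leq u$ is $(y,c)$. By~(b), we have
$B[s]\subseteq B[s']$, and the new balls in blocks $\leq u$ occupy exactly that
slot. At stage~$s'$, either the slot is declared finished, or a reset restores
$B[s]$. In the second case, Lemma~\ref{lem:wait} shows that nothing more
happens in blocks $\leq u$ before the next $\beta$-stage. This gives~(a).

Finally, assume~(a) for the longest gate~$\beta$ of~$\alpha$; we prove~(b)
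for~$\alpha$. As~$\beta$ is not initialized and~$\alpha$ is visited again,
$\beta$ finishes~$T$ and discards it at some stage $s\in(u,t]$. By~(a), the
conclusion holds with~$s$ in place of~$t$.

When~$\beta$ discards~$T$, no gate of~$\alpha$ holds a task. Neither does any
node to the right of~$\alpha^+$. Indeed, if such a node extends~$\beta^+$, it
has not been visited since it was initialized at stage~$u$; and otherwise it is
initialized at stage~$s$. As in Lemma~\ref{lem:wait}, no other nodes issue
tasks or reset before stage~$t$. So during $[s,t)$, all resets have target at
least~$s$, and balls enter only blocks greater than~$u$. This gives~(b).
\end{proof}

\begin{lem}\label{lem:rule}
The construction obeys the rule~$(*)$.
\end{lem}

\begin{proof}
We show by induction that every task~$T$ issued at a stage~$t$ has the
following property. If $(y,c)\in T$, $c\leq a\vee b$, $y<x\leq t$ and
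$a,b\in L_x$, then one of the slots $(x,a)$, $(x,b)$ belongs to~$T$ or is
occupied in $B[t]$. This suffices, because a task can be executed only at the
stage at which it is issued.

Write $T=T(y_0,c_0;u,t;e)$. If $x>u$, then since $c\nleq e$, one of $a,b$ is
not below~$e$, and the corresponding slot is in~$T$. If $x\leq u$, then $(y,c)$
is the leading slot and $y<u$, so~$T$ is a child of a task~$T'$ of date~$u$
that contains $(y,c)$. By induction, one of the two slots is occupied in $B[u]$
or belongs to~$T'$. In the second case it is already finished, because $x>y$.
Either way it is occupied in $B[t]$, by Lemma~\ref{lem:task}(a).
\end{proof}

\begin{lem}\label{lem:path}
There is an infinite path through the tree, the \emph{true path}, each node of
which is visited infinitely often and initialized only finitely often.
\end{lem}

\begin{proof}
The root has these properties. Suppose that~$\alpha$ has them. If~$\alpha$ is a
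$\mathcal P$-node, it acts at most once after its last initialization,
so~$\alpha^+$ has them too. If~$\alpha$ is a gate with finitely many
$\alpha$-stages, then $\alpha\cat\fin$ has them.

Now suppose that~$\alpha$ is a gate with infinitely many $\alpha$-stages. A
task has finitely many slots and each slot gets finitely many trials,
so~$\alpha$ reaches Step~3 infinitely often. Since $\alpha\cat\infty$ is
initialized only when~$\alpha$ is, it has the required properties.
\end{proof}

\begin{lem}\label{lem:P}
Each~$\mathcal P_i$ is satisfied. Moreover, for each~$\alpha$ on the true path
there are infinitely many sound stages~$t$ at which~$\alpha$ is visited and
such that no ball ever enters block~$t$.
\end{lem}

\begin{proof}
Let~$\sigma$ be the node for~$\mathcal P_i$ on the true path, and suppose that
it picks its final witness~$y$ at stage~$s$. From then on, the only nodes that
issue tasks or reset are~$\sigma$, its gates, its extensions and the nodes to
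its right. At the moment when~$y$ is picked, none of them holds a task, none
except~$\sigma$ has a witness, and block~$y$ is empty. All later witnesses are
greater than~$y$. So if~$\sigma$ never acts after stage~$s$, then $y\notin O_c$,
and it is not the case that $\Phi^{A_d}(y)=0$.

Suppose instead that~$\sigma$ acts at stage $u>s$, and let~$t$ be the next
$\sigma$-stage. By Lemmas~\ref{lem:wait} and~\ref{lem:task}(b), the slot
$(y,c)$ is occupied in $B[t]$, and $A_d[t]\res u=A_d[u]\res u$. When~$\sigma$
is visited at stage~$t$, the nodes listed above again hold no tasks, and none
except~$\sigma$ has a witness. Since~$\sigma$ does not act again, $t$ is sound
and no ball enters a block $\leq t$ from stage~$t$ on. Hence
$\Phi^{A_d}(y)=0$ and $y\in O_c$. Also, no ball ever enters block~$t$.

The second case occurs for infinitely many~$i$, since it occurs whenever~$\Phi$
is the constant~$0$ functional. This proves the last claim.
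\end{proof}

\begin{lem}
For all $a,b\in L$, we have $A_{a\vee b}\leT A_a\oplus A_b$.
\end{lem}

\begin{proof}
The oracle computes~$C$. Consider a ball of a slot $(y,c)$ with
$c\leq a\vee b$. Using the oracle, find $x>y$ such that $a,b\in L_x$ and
neither $(x,a)$ nor $(x,b)$ is occupied in the final set~$B$. There is such
an~$x$ by Lemma~\ref{lem:P}, and we can recognize it because each slot has only
$M(x)$ balls.

Suppose that the ball enters at a stage $s\geq x$ and remains in~$B$. Then
$s+1$ is sound, so by~$(*)$ one of the two slots is occupied in
$B[s+1]\subseteq B$, a contradiction. Thus the ball is in~$B$ if and only if it
enters at some stage $s<x$ with $s+1$ sound. The oracle can decide this.
\end{proof}

\begin{lem}
Each~$\mathcal N_i$ is satisfied.
\end{lem}

\begin{proof}
Assume the hypothesis of~$\mathcal N_i$, let~$\beta$ be its gate on the true
path, and put $m=a\wedge b$. Then $\lim_t\ell(\beta,t)=\infty$, so
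$\beta\cat\infty$ is on the true path. By Lemma~\ref{lem:P}, there are
infinitely many sound $\beta$-stages after the last initialization of~$\beta$.
List them as $t_0<t_1<\cdots$. We claim that for each~$k$, either
\begin{enumerate}
\item[(i)] $B[t_k]$ and $B[t_{k+1}]$ agree in the blocks below~$t_k$; or
\item[(ii)] $\beta$ opens a trial at stage~$t_k$ and closes it, without a
  reset, at stage~$t_{k+1}$.
\end{enumerate}

Let~$s$ be the last $\beta$-stage before~$t_{k+1}$, so $s\geq t_k$. By
Lemma~\ref{lem:wait}, the resets in $(s,t_{k+1})$ have target greater than~$s$.
Suppose first that there is no reset at stage~$s$. Then~$s$ is sound, so
$s=t_k$. If~$\beta$ reaches Step~3 at stage~$s$, then any task issued at that
stage waits at~$\beta$ or at a longer gate, and~(i) follows from
Lemma~\ref{lem:wait}. Otherwise~$\beta$ opens a trial, and~(ii) holds
because~$t_{k+1}$ is sound.

Now suppose that there is a reset at stage~$s$, with target~$r$. It is
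performed by~$\beta$ or by a node extending~$\beta^+$, so~$r$ is a
$\beta$-stage. No reset in $[r,s)$ has target $\leq r$, so~$r$ is sound. Also
$r\geq t_k$, since~$t_k$ is sound. Hence $r=t_k$, and~(i) follows
from~\eqref{eq:reset} and Lemma~\ref{lem:wait}. This proves the claim.

To compute $\lim_tZ_t(x)$ from~$A_m$, first find~$\delta$ with $g(\delta)>x$.
Then find~$j$ such that
\[
\ell(\beta,t_j)>x\qquad\text{and}\qquad A_m[t_j]\res\delta=A_m\res\delta,
\]
and output $Z_{t_j}(x)$. This is possible because~$C$ computes the
sequence~$(t_k)$. It remains to show that $Z_{t_k}(x)=Z_{t_{k+1}}(x)$ for all
$k\geq j$. The length of agreement exceeds~$x$ at both stages, and
$C\res t_k$ does not change between them. So in case~(i) the computation
$\Phi^{A_a}(x)$ is preserved, and we are done.

In case~(ii), let $(y,c)$ be the slot on trial. If $c\nleq m$, then by
Lemma~\ref{lem:task}(b) and the choice of~$e$, one of $A_a\res t_k$ and
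$A_b\res t_k$ is preserved, and again we are done. If $c\leq m$, then
$B[t_{k+1}]\setminus B[t_k]$ contains a ball of the slot $(y,c)$. By soundness,
this ball is in~$B$ but not in $B[t_j]$, so $y\geq\delta$. Since $(Z,g)$ is
honest, $Z\res g(y)$ cannot change during $y+1$ successive trials. The absence
of a reset therefore means that $Z_{t_k}\res g(y)=Z_{t_{k+1}}\res g(y)$, and
$x<g(\delta)\leq g(y)$.
\end{proof}

This proves Theorem~\ref{thm:embed}. As~$\D_n$ is only an upper semilattice, we
treat meet as a ternary relation in the following corollary.

\begin{cor}\label{cor:exists}
For $2\leq n\leq\omega$, the existential theory of $(\D_n,\leq,\vee,\wedge)$ is
decidable and does not depend on~$n$.
\end{cor}

\begin{proof}
An existential sentence that holds in a finite lattice holds in~$\D_n$, by
Theorem~\ref{thm:embed}. Conversely, suppose that it holds in~$\D_n$, and
let~$F$ be the set of values of its terms under a satisfying assignment.
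Whenever an element of~$F$ is a lower bound but not the infimum of a pair
from~$F$, choose a lower bound of the pair that witnesses this. Adjoin these
degrees and~$\mathbf0$ to~$F$, and close under joins. The result is a finite
lattice that satisfies the sentence, and its size is computably bounded in
terms of the sentence. So it is enough to examine finitely many finite
lattices.
\end{proof}

Our embedding sends~$0$ to the degree of~$C$, which need not be computable, and
it makes no attempt to code the halting set.

\begin{qu}\label{qu:ends}
Does every finite lattice with more than one element embed into~$\D_2$ with $0$
and~$1$ preserved?
\end{qu}

\section{Meets cannot always be infima in the Turing degrees}\label{sec:no}

The sets built in Section~\ref{sec:embed} are c.e.\ in and above~$C$. So when
$L=S_8$, Theorem~\ref{thm:LS} shows that their meets are not all infima in the
Turing degrees. For larger lattices, no construction can avoid this.

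\begin{thm}\label{thm:no}
The lattice of subspaces of $\mathbb F_2^{12}$ has no embedding into the Turing
degrees all of whose values are d.c.e. Hence ``$\omega$-c.e.''\ cannot be
replaced by ``$\Delta^0_2$'' in Theorem~\ref{thm:embed}.
\end{thm}

Suppose that $c\mapsto\deg(X_c)$ is such an embedding, with each~$X_c$ d.c.e.,
and fix d.c.e.\ approximations to these sets. We write $\leq$ for inclusion of
subspaces, and we put
\[
A_c=\{\langle y,c'\rangle\mid c'\leq c\text{ and }y\in X_{c'}\}.
\]
Then $A_c\equiv_{\rm T}X_c$, and $A_c[t]\subseteq A_{c'}[t]$ whenever
$c\leq c'$. Let $A_c\res s$ be the restriction to $y<s$. Write
$\mathbb F_2^{12}=W\oplus U_1\oplus U_2$, with summands of dimension~$4$, and
fix a subspace $d\leq W$ of dimension~$2$. We will reach a contradiction by
showing that $A_W\leT A_d$.

The outline resembles the proof that sets of random strings never form a
truth-table minimal pair~\cite[Section~2]{CDELM}. We enumerate candidates,
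infinitely many of which are true, and we use common lower bounds to pick out
the true ones. Here a candidate is a guess at an initial segment of~$A_W$. The
candidates come from two successive permissions, in the manner of Lachlan and
Soare~\cite{LS}. The new difficulty is that a d.c.e.\ set can depart from a
guess and later return to it. We use the Fano plane to foresee such returns.

\subsection{Candidates}

\begin{lem}\label{lem:EF}
There are c.e.\ sets $E\leT A_{U_1}$ and $F\leT A_{U_2}$, neither of which is
computable from~$A_W$.
\end{lem}

\begin{proof}
Let $E=\{\langle z,t\rangle\mid z\in A_{U_1}[t]\setminus A_{U_1}\}$, the
Lachlan set of~$A_{U_1}$. It is c.e.\ and computable from~$A_{U_1}$, and~$A_c$
is c.e.\ in~$E$ for every $c\leq U_1$. If $E\leT A_W$, then
\[
c\mapsto\deg(A_c\oplus A_W)=\deg(A_{c+W})
\]
embeds the subspace lattice of~$U_1$ into the degrees c.e.\ in and above~$A_W$.
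That lattice contains a copy of~$S_8$: take the five subspaces of a
$2$-dimensional subspace, two $3$-dimensional subspaces containing it,
and~$U_1$. This contradicts Theorem~\ref{thm:LS}. We obtain~$F$ from~$U_2$ in
the same way.
\end{proof}

\begin{lem}\label{lem:cand}
There is a c.e.\ set of pairs $(r,s)$, called \emph{candidates}, with the
following properties.
\begin{enumerate}
\item[(a)] For each candidate, the set of $c\leq W$ with
  $A_c[r]\res s=A_c\res s$ is closed under sums.
\item[(b)] There are candidates with arbitrarily large~$s$ that are
  \emph{true}, meaning that $A_W[r]\res s=A_W\res s$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $m\leq W$ we define a function~$f_m$. Let $f_m(i,j)=p$ if~$i$
enters~$E$ at stage~$p$, the number~$j$ enters~$F$ at a stage $q>p$, and there
are $w,r\leq p$ and $r'\geq q$ such that
\[
A_m[r]\res w=A_m[r']\res w\neq A_m\res w.
\]
Otherwise, let $f_m(i,j)=0$.

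Given~$p$, the oracle~$A_m$ can find a stage after which none of the incorrect
configurations $A_m[r]\res w$ with $w,r\leq p$ occurs again. For each of them,
it waits until a missing element of~$A_m$ has entered or a superfluous element
has left. Since the approximation is d.c.e., the resulting difference is
permanent. This stage bounds $r'$, and hence~$q$. It follows that
$f_m\leT E\oplus A_m$, because~$E$ supplies~$p$. Also $f_m\leT F\oplus A_m$,
because~$F$ supplies~$q$, which bounds~$p$. As $(m+U_1)\cap(m+U_2)=m$, there is
a functional~$\Delta_m$ with $f_m=\Delta_m^{A_m}$. For $a,b\leq W$, fix also a
functional~$\Gamma_{a,b}$ that computes $A_{a+b}$ from $A_a\oplus A_b$.

Declare $(r,s)$ to be a candidate if there are~$i$ entering~$E$ at a stage~$p$,
$j$ entering~$F$ at a stage $q>p$, and numbers $w,r'$ such that
\begin{enumerate}
\item[(i)] $s\leq w\leq p$, $r\leq p$, $r'\geq q$, and
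  $A_W[r]\res w=A_W[r']\res w$;
\item[(ii)] for each $m\leq W$, the computation $\Delta_m(i,j)$ with the finite
  oracle $A_m[r]\res s$ converges to a value less than~$p$; and
\item[(iii)] for all $a,b\leq W$, the functional~$\Gamma_{a,b}$ computes
  $A_{a+b}[r]\res s$ from the finite oracles $A_a[r]\res w$ and $A_b[r]\res w$.
\end{enumerate}
This is a c.e.\ condition. Suppose that $A_a[r]\res s=A_a\res s$. Then
$f_a(i,j)<p$ by~(ii), so~(i) and the definition of~$f_a$ give
$A_a[r]\res w=A_a\res w$. If the same holds for~$b$, then
$A_{a+b}[r]\res s=A_{a+b}\res s$ by~(iii). This proves~(a).

For~(b), given~$i$, we use~$A_W$ to compute the following, in order:
\begin{itemize}
\item a number $s(i)\geq i$ exceeding the uses of $\Delta_m^{A_m}(i,j)$ for all
  $m\leq W$ and $j\leq i$;
\item a number $w(i)\geq s(i)$ exceeding the uses with which
  the~$\Gamma_{a,b}$ compute $A_{a+b}\res s(i)$;
\item a stage $r(i)$ with $A_W[r(i)]\res w(i)=A_W\res w(i)$; and
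\item a number $h(i)$ exceeding $w(i)$, $r(i)$, and all $f_m(i,j)$ with
  $j\leq i$.
\end{itemize}
Let~$I$ be the set of~$i$ that enter~$E$ after stage $h(i)$. It is c.e.\
in~$A_W$, and it is infinite because $E\not\leT A_W$. For infinitely many
$i\in I$, some $j\leq i$ enters~$F$ after~$i$ enters~$E$. Otherwise~$A_W$ could
compute $F(j)$ by finding a large $i\in I$ with $i\geq j$ and enumerating~$F$
until~$i$ has entered~$E$. For each of these infinitely many~$i$, the pair
$(r(i),s(i))$ is a true candidate, as witnessed by $w(i)$ and any sufficiently
large~$r'$.
\end{proof}

\subsection{Foreseeing a return}

Fix a candidate $(r,s)$. The definitions and reductions below are uniform in
its position in the enumeration of candidates.

For $c\leq W$ and $t\geq r$, say that~$c$ is \emph{home} at stage~$t$ if
$A_c[t]\res s=A_c[r]\res s$, and that it is \emph{away} otherwise. Subspaces of
a subspace that is home are also home. We say that~$c$ is \emph{finally} home,
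or away, if it is so at all large stages. Call a stage $t\geq r$ \emph{good} if
the subspaces of~$W$ that are home at~$t$ are closed under sums. Goodness is
decidable, and all large stages are good by Lemma~\ref{lem:cand}(a).

For $c\leq W$ and a good stage~$t$, let $t_0=t$, and let $t_{k+1}$ be the first
good stage after~$t_k$ at which some element of $A_c[t_k]\res s$ is absent, if
there is such a stage. Put
\[
R_c(t)=\{t_1,t_2,\dots\}.
\]
This set is finite, and membership in it is decidable. Moreover, $A_c$ can list
it completely, since $t_{k+1}$ exists if and only if
$A_c[t_k]\res s\nsubseteq A_c$. So for $p,q\leq W$, each of $A_p$ and~$A_q$ can
decide whether $R_p(t)\cap R_q(t)$ is empty. Hence so can $A_{p\cap q}$.

Let $m_1,m_2$ be distinct $1$-dimensional subspaces of~$d$. Consider a
$3$-dimensional subspace~$a$ with $d\leq a\leq W$. For $i=1,2$, let $p_i$
and~$q_i$ be the two $2$-dimensional subspaces of~$a$, other than~$d$, that
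contain~$m_i$. We call~$a$ \emph{steady} at a good stage~$t$ if
\[
R_{p_1}(t)\cap R_{q_1}(t)=R_{p_2}(t)\cap R_{q_2}(t)=\emptyset.
\]
Since $p_i\cap q_i=m_i\leq d$, the oracle~$A_d$ decides steadiness. Also, $a$
is steady at all large stages, as the approximation to $A_W\res s$ settles.

\begin{lem}\label{lem:fano}
Suppose that at the good stage~$t$, the subspace~$d$ is home, while~$a$ is away
and steady. Then~$a$ is finally away.
\end{lem}

\begin{proof}
Assume that~$a$ is finally home. Then no element of $A_a[r]\res s$ ever leaves.
So whenever a subspace $c\leq a$ is away, the approximation to $A_c\res s$ has
an \emph{extra} element, one not in $A_c[r]$. This element is absent
whenever~$c$ is home.

At stage~$t$, all of $p_1,q_1,p_2,q_2$ are away, since each of them spans~$a$
together with~$d$. Let~$t^*$ be the first good stage after~$t$ at which one of
the four is home. By symmetry, we may assume that it is~$p_1$. Let~$t^+$ be the
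first good stage $\geq t^*$ at which~$m_2$ is home. We show that
$t^+\in R_c(t)$ for both $c=p_2$ and $c=q_2$, contrary to steadiness.

Let~$u$ be the greatest element of $\{t\}\cup R_c(t)$ below~$t^+$. It is enough
to find an element of $A_c[u]\res s$ that is absent at stage~$t^+$.

\smallskip
\emph{Case $1$: $m_2$ is away at stage~$u$.} Then an extra element of
$A_{m_2}[u]\res s$ will do, as $m_2\leq c$ and~$m_2$ is home at stage~$t^+$.

\smallskip
\emph{Case $2$: $m_2$ is home at stage~$u$.} By the choice of~$t^+$ we have
$u<t^*$, so~$c$ is away at stage~$u$. The subspace $x=c\cap p_1$ has
dimension~$1$, and it differs from~$m_2$ because $p_1\neq d$. Thus $c=m_2+x$.
Since~$u$ is good, $x$ is away at stage~$u$. An extra element of
$A_x[u]\res s$ has left by stage~$t^*$, when~$p_1$ is home. As the
approximation is d.c.e., it is still absent at stage~$t^+$.
\end{proof}

\subsection{Verification}

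\begin{lem}\label{lem:true}
The oracle~$A_d$ decides which candidates are true.
\end{lem}

\begin{proof}
Let $a_1,a_2,a_3$ be the $3$-dimensional subspaces of~$W$ that contain~$d$. Any
two of them have intersection~$d$ and sum~$W$. Given a candidate, call a good
stage \emph{decisive} if at that stage~$d$ is home, some~$a_k$ is away, and all
three are steady. The oracle~$A_d$ recognizes decisive stages. At a decisive
stage, at least two of the~$a_k$ are away, by goodness. Those that are away are
finally away, by Lemma~\ref{lem:fano}. Conversely, if~$d$ is finally home and
some~$a_k$ is finally away, then all large stages are decisive.

For $k\neq l$, let $Y_{kl}$ be the set of positions of those candidates for
which~$d$ is finally home, there is a decisive stage, and both $a_k$ and~$a_l$
are away at the first decisive stage. The oracle~$A_{a_k}$ computes $Y_{kl}$ as
follows. If~$d$ is finally away or~$a_k$ is finally home, it answers no.
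Otherwise there is a decisive stage, and it finds the first one and inspects
it. By symmetry $Y_{kl}\leT A_{a_l}$, and so $Y_{kl}\leT A_d$.

A candidate is true if and only if~$d$ is finally home and there is no decisive
stage. When~$d$ is finally home, the latter condition says that its position is
in none of $Y_{12}$, $Y_{13}$ and~$Y_{23}$.
\end{proof}

By Lemmas~\ref{lem:cand}(b) and~\ref{lem:true}, $A_d$ can find arbitrarily long
initial segments of~$A_W$. Thus $A_W\leT A_d$, although $W\nleq d$. This
contradiction proves Theorem~\ref{thm:no}.

Lemmas~\ref{lem:cand} and~\ref{lem:fano} both depend on the fact that an
element which has left cannot come back.

\begin{qu}
For each finite $n\geq3$, is there a finite lattice that has no embedding into
the Turing degrees with only $n$-c.e.\ values?
\end{qu}

\end{document}
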